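\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate,url}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rk}{\operatorname{rk}}

\title{Recognising Sidorenko hypergraphs is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A uniform hypergraph is Sidorenko if, at every edge density, its homomorphism density is asymptotically minimised by the random host. We show that, for each $r\geq 3$, no algorithm can decide whether a given $r$-uniform hypergraph is Sidorenko. The problem of classifying such hypergraphs therefore has no effective solution, and no effective proof system accounts for all of them. The main step is a transfer theorem that converts an arbitrary linear entropy inequality into Sidorenko's inequality for a single hypergraph of prescribed uniformity. Its proof uses entropy, Behrend's construction and a tower of quasirandom hypergraphs which forces long loose paths to fold onto one another.
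\end{abstract}

\section{Introduction}

For an $r$-uniform hypergraph, or $r$-graph, $\HH$ and an \emph{$r$-graphon} $W$, by which we mean a bounded symmetric measurable function $W:[0,1]^r\to[0,\infty)$, let
\[
t_\HH(W)=\int_{[0,1]^{V(\HH)}}\prod_{e\in E(\HH)}W(x_e)\,dx .
\]
Writing $\K_r$ for a single edge, we call $\HH$ \emph{Sidorenko} if
\begin{equation}\label{eq:sid}
t_\HH(W)\geq t_{\K_r}(W)^{e(\HH)}
\end{equation}
for every $W$. This paper is about the problem of saying which $r$-graphs have this property.

Sidorenko~\cite{Sid93} conjectured that all bipartite graphs do, and observed that some $r$-partite $r$-graphs do not. A counterexample for graphs has now been announced as well~\cite{OAI}, so what remains, in every uniformity, is the classification problem. Szegedy~\cite{Sz} put this forward as a natural goal, found large families of Sidorenko hypergraphs by entropy methods and suggested that the answer might be topological. Conlon, Lee and Sidorenko~\cite{CLS} gave the problem an application by proving that a failure of~\eqref{eq:sid} improves the deletion bound for the extremal number of $\HH$. They also found many failures, and Conlon, Lee and Versteegen~\cite{CLV} found more, including all tight cycles of odd uniformity, through a connection with positive graphs. Our main result is that, for hypergraphs, this programme cannot end in a checkable criterion.

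\begin{theorem}\label{thm:main}
For each fixed $r\geq3$, it is undecidable whether a given connected $r$-partite $r$-graph is Sidorenko.
\end{theorem}

A standard sampling argument shows that any failure of~\eqref{eq:sid} is witnessed by a finite $r$-graph, so the non-Sidorenko $r$-graphs can be listed by an algorithm. By Theorem~\ref{thm:main}, the Sidorenko ones cannot. Thus no effective collection of rules, whether based on Cauchy--Schwarz, reflections or entropy, generates all of them. Since a finite witness can be verified in ZFC, we also get the following.

\begin{corollary}
Let $r\geq3$. The order of the smallest witness to the failure of~\eqref{eq:sid} is not bounded by any computable function of $\HH$. Moreover, if ZFC is consistent, then some $r$-graph is Sidorenko but cannot be proved to be so in ZFC.
\end{corollary}

Undecidability entered this area with the theorem of Hatami and Norine~\cite{HN} on linear inequalities between homomorphism densities (see~\cite{BRW} for signed kernels and~\cite{LL} for hypergraph Tur\'an densities). Their proof stores a Diophantine equation in the coefficients of the inequality. There is no room for this in~\eqref{eq:sid}, which has no coefficients and whose right-hand side only sees the edge density. We work instead at the scale of exponents, where counting homomorphisms becomes a matter of entropy.

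Write $h$ for Shannon entropy, all of our random variables having finite range. A \emph{form} is an expression $L=\sum_{\emptyset\neq S\subseteq[n]}c_Sh(X_S)$ with integer coefficients, where $X_S=(X_i)_{i\in S}$. It is \emph{valid} if it is non-negative for all jointly distributed $X_1,\dots,X_n$. A \emph{linear counterexample} to $L$ is a list of integer matrices $A_1,\dots,A_n$, all with the same number of columns, such that $\sum_Sc_S\rk A_S<0$, where $A_S$ is obtained by stacking the $A_i$ with $i\in S$. The heart of the paper is the following transfer theorem.

\begin{theorem}\label{thm:transfer}
There is an algorithm which, given $r\geq3$ and a form $L$, outputs a connected $r$-partite $r$-graph $\HH$ such that
\begin{enumerate}[(i)]
\item if $L$ is valid, then $\HH$ is Sidorenko;
\item if $L$ has a linear counterexample, then $\HH$ is not Sidorenko.
\end{enumerate}
\end{theorem}

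Two difficulties have to be overcome. The first is that $L$ has terms of both signs, so we need pieces of $\HH$ whose count falls short of the random count by an exactly prescribed power. These are built in Section~\ref{sec:partite}, at the price of a large uniformity. The second is that $L$ has many variables, each with its own role, whereas $W$ is a symmetric function of as few as three. In Section~\ref{sec:uniform}, we represent the variables by loose paths with different colour patterns and construct a host in which each path transmits its own variable and nothing else.

To deduce Theorem~\ref{thm:main}, we apply Theorem~\ref{thm:transfer} to the forms below. The resulting $r$-graph is Sidorenko if and only if the machine $M$ runs forever.

\begin{proposition}\label{prop:machine}
From a Turing machine $M$, one can compute a form $L_M$ which is valid if $M$ never halts on the empty tape and has a linear counterexample otherwise.
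\end{proposition}

Entropy inequalities subject to exact side conditions were shown to be undecidable by Li~\cite{Li} and by K\"uhne and Yashfe~\cite{KY}. Our application does not allow side conditions, so we give a full proof of Proposition~\ref{prop:machine} in Section~\ref{sec:machine}. It combines the synthetic geometry of Yashfe~\cite{Y} with an amplification idea that Mehta, Slofstra and Zhao~\cite{MSZ} used for operator inequalities.

\section{From entropy inequalities to partite hypergraphs}\label{sec:partite}

A \emph{colouring} of an $m$-graph is a map from its vertices to $[m]$ which is bijective on each edge. A \emph{coloured $m$-graph} is an $m$-graph without isolated vertices together with a colouring, and we list the vertices of each edge in order of colour. The \emph{total correlation} of a random vector $X=(X_i)$ is
\[
D(X)=\sum_ih(X_i)-h(X)\geq0 .
\]
We say that a coloured $m$-graph $\G$ is \emph{entropy-Sidorenko} if, for every $X=(X_1,\dots,X_m)$, there is a random vector $Y=(Y_v)_{v\in V(\G)}$ whose restriction to each edge has the law of $X$ and which satisfies $D(Y)\leq e(\G)D(X)$. If $\G$ has $e$ edges and $v_i$ vertices of colour $i$, so that $v_i\leq e$, then this inequality reads
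\begin{equation}\label{eq:ent}
h(Y)\geq e\,h(X)-\sum_i(e-v_i)h(X_i).
\end{equation}
The following lemma is the usual entropy approach to Sidorenko's inequality, as in~\cite{Sz}.

\begin{lemma}\label{lem:jensen}
Every entropy-Sidorenko $r$-graph $\HH$ is Sidorenko.
\end{lemma}

\begin{proof}
By approximation, we may take $W$ to be a function on $[n]^r$ with mean $\rho>0$. Let $X$ have law proportional to $W$, so that $\EE\log W(X)=\log\rho+r\log n-h(X)$. By Jensen's inequality and~\eqref{eq:ent},
\[
\log t_\HH(W)\geq e\,\EE\log W(X)+h(Y)-v(\HH)\log n\geq e\log\rho+\sum_i(e-v_i)\big(\log n-h(X_i)\big),
\]
and each term of the last sum is non-negative.
\end{proof}

Our counterexamples will start from linear data. Let $\G$ be a coloured $m$-graph with colouring $c$, let $Z$ be a finite vector space over $\Fp$ and let $A_1,\dots,A_m$ be linear maps on $Z$ with ranks $d_1,\dots,d_m$. Call $(z_e)\in Z^{E(\G)}$ \emph{consistent} if $A_iz_e=A_iz_f$ whenever $e$ and $f$ share their vertex of colour $i$. For $B\subseteq Z$ and independent uniform $z_e\in Z$, put
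\begin{equation}\label{eq:nu}
\nu_\G(B)=\mathbb{P}\big[(z_e)\text{ is consistent and every }z_e\in B\big]\prod_{v\in V(\G)}p^{d_{c(v)}(\deg v-1)} .
\end{equation}

\begin{proposition}\label{prop:partite}
From a form $L$, one can compute an integer $m\geq2$ and a non-empty coloured $m$-graph $\G$, possibly with repeated edges, with the following properties.
\begin{enumerate}[(i)]
\item If $L$ is valid, then $\G$ is entropy-Sidorenko.
\item If $L$ has a linear counterexample, then, for all large primes $p$, there are linear maps $A_1,\dots,A_m$ on an $\Fp$-space $Z$ whose kernels span $Z$ and a set $B\subseteq Z$ of density $p^{-o(1)}$ such that $\nu_\G(B)\leq1/p$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first modify $L$ three times. Each modification preserves both validity and the existence of a linear counterexample.

Let $\kappa_i=\sum_{S\ni i}c_S$ and call $L$ \emph{balanced} if every $\kappa_i$ is zero. If some $\kappa_i<0$, then $L$ fails when $X_i$ is the only non-constant variable, and we replace it by the balanced form $-D(X_1,X_2)$. Otherwise, we replace it by the balanced form
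\[
L-\sum_i\kappa_i\,h(X_i\mid X_{[n]\setminus\{i\}})\leq L .
\]
Chan's theorem~\cite{Chan} (see also \cite[Theorem~1]{Kaced}) states that this form is valid whenever $L$ is.

Next, set $m=2n$ and substitute the pair $(X_i,X_{n+i})$ for $X_i$. The form remains balanced. Given a counterexample $z\mapsto A_iz$, introduce new coordinates $u_1,\dots,u_n$ and let $X_i$ and $X_{n+i}$ be represented by $A_iz+u_i$ and $u_i$. This increases $\rk A_S$ by $\sum_{i\in S}\dim u_i$, which does not affect a balanced form. We thereby obtain a counterexample, again denoted $A_1,\dots,A_m$, which is \emph{pairwise independent}, that is, $\rk A_{\{i,j\}}=d_i+d_j$ for $i\neq j$, where $d_i=\rk A_i$.

Finally, a balanced form is an integer combination of the quantities $D(S):=D(X_S)$ with $|S|\geq2$. For each $S$ with $|S|\geq3$, fix distinct $a,b,c\in S$ and let
\[
N(S)=D(S\setminus\{a\})+D(S\setminus\{b\})+D(S\setminus\{c\})-D(S).
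\]
Working downwards from the largest sets, we can write $L$ as an integer combination of the $D(S)$ and $N(S)$ in which only terms $D(S)$ with $|S|=2$ have negative coefficients. Delete those terms and add one copy of $D(\{1,2\})$. This can only increase $L$ and does not change its value on a pairwise independent counterexample. We may therefore assume that $L$ is a non-empty sum of terms $D(S)$ and $N(S)$, with repetitions allowed.

We let $\G$ be a disjoint union of gadgets, one for each term. For $D(S)$, put $S_1=S_2=S$. For $N(S)$, let $S_1,S_2,S_3$ be $S\setminus\{a\}$, $S\setminus\{b\}$, $S\setminus\{c\}$. In both cases, the term equals $\sum_jD(S_j)-D(S)$. The gadget has a \emph{central} vertex of colour $i$ for each $i\in S$ and an edge for each $S_j$. This edge consists of the central vertices with colours in $S_j$ and new vertices of the other colours.

For (i), give the central vertices of each gadget the law of $X_S$ and complete each edge to a copy of $X$, conditionally independently. The total correlation on the gadget is $D(S)+\sum_j(D(X)-D(S_j))$. Treating the gadgets independently, we get $D(Y)=e(\G)D(X)-L\leq e(\G)D(X)$.

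For (ii), reduce the matrices modulo a prime $p$ so large that no $\rk A_S$ changes, and view them as maps on $Z=\Fp^d$. By pairwise independence, $\ker A_1+\ker A_2=Z$. From now on, $D(S)$ and $N(S)$ are evaluated with ranks in place of entropies. As $\nu_\G(B)$ is multiplicative over gadgets and $L\leq-1$, it is enough to choose $B$ so that each gadget contributes at most $p^{D(S)}$ or $p^{N(S)}$, as appropriate. The gadget for $D(S)$ has $p^{2d-\rk A_S}$ consistent pairs, so it contributes at most $p^{D(S)}$ for any $B$.

For each gadget $N(S)$, fix an integer basis for the rational space of relations $\sum_{i\in S}\lambda_iA_i=0$, where the $\lambda_i$ are row vectors. For large $p$, this is also a basis for the relations modulo $p$. To each basis element attach the functional $\psi=\lambda_aA_a-\lambda_bA_b$. By Behrend's theorem~\cite{Behrend}, there is a set $F\subseteq\Fp$ of size $p^{1-o(1)}$ with no non-trivial three-term progression. Let
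\[
B=\bigcap_\psi\psi^{-1}(F+u_\psi).
\]
The number of functionals does not depend on $p$, so, by averaging, some choice of the shifts $u_\psi\in\Fp$ gives $B$ density $p^{-o(1)}$.

Let $z_1,z_2,z_3\in B$ be consistent for this gadget and, for $i\in S$, let $y_i$ be the common value of the $A_iz_j$ with $i\in S_j$. For a basis relation, put $\delta=\sum_{i\in S}\lambda_iy_i$ and $\psi_0=\lambda_ay_a-\lambda_by_b$. Applying the relation to $z_1$ and $z_2$ gives
\[
\psi(z_1)=\psi_0-\delta,\qquad\psi(z_2)=\psi_0+\delta,\qquad\text{while}\qquad\psi(z_3)=\psi_0 .
\]
Hence $\delta=0$. This holds for the whole basis, so $(y_i)_{i\in S}$ lies in the image of $A_S$. There are thus at most $p^{\rk A_S}\prod_jp^{d-\rk A_{S_j}}$ consistent triples in $B$. Multiplying by $p^{-3d}$ and by the factor $p^{\sum_j\sum_{i\in S_j}d_i-\sum_{i\in S}d_i}$ from~\eqref{eq:nu} gives exactly $p^{N(S)}$.
\end{proof}

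When $|S|=3$, the gadget for $N(S)$ is a loose triangle. Our use of Behrend's construction extends its use by Fox, Sah, Sawhney, Stoner and Zhao~\cite{FSSSZ} in determining the minimum density of that hypergraph.

\section{Reducing the uniformity}\label{sec:uniform}

In this section, we prove Theorem~\ref{thm:transfer}. Fix $r\geq3$ and let $\G$ be the coloured $m$-graph given by Proposition~\ref{prop:partite}. All other hypergraphs will be free of repeated edges.

\subsection{The construction}

Let $c_0c_1\cdots c_k$ be a word over $[r]$ in which consecutive letters differ. The \emph{path} with this word is the coloured $r$-graph with edges $e_1,\dots,e_k$, where $e_l$ consists of two \emph{spine} vertices $u_{l-1}$ and $u_l$, of colours $c_{l-1}$ and $c_l$, and $r-2$ vertices of its own. We say that $u_l$ has \emph{height} $l$ and $e_l$ has \emph{level} $l$. We call $u_k$ the \emph{root}, $u_1,\dots,u_{k-1}$ the \emph{inner} vertices and all remaining vertices, including $u_0$, the \emph{leaves}. A \emph{bundle} is a union of copies of a path which share all of their leaves and are otherwise disjoint.

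For $i,j\in[m]$, define the words
\[
\sigma_i=(12)^{i-1}(132)(12)^{m-i},\qquad w_j=(132)^{j-1}(12)(132)^{m-j}.
\]
We first build a coloured $r$-graph $\HH_0$. It has a vertex of colour $1$, called a \emph{hub}, for each edge of $\G$. For each vertex $v$ of $\G$, of colour $i$ say, we add a bundle of \emph{type} $i$. This consists of $\deg v$ paths with word $2\sigma_i1$, rooted at the hubs of the edges containing $v$.

To obtain $\HH$, we add one more bundle for each colour $c\in[r]$, called an \emph{anchor}. Its paths have $6m+1$ edges and an arbitrary fixed word ending in $c$, and one of them is rooted at each vertex of $\HH_0$ of colour $c$. In every bundle, all vertices other than the roots are new. Clearly, $\HH$ is connected and $r$-partite.

The purpose of the anchors is to make the colouring of $\HH_0$ rigid. In any colouring $\chi$ of $\HH$, the colours of the leaves of a path determine those of $u_1,u_2,\dots$ in turn. So all paths in a bundle are coloured alike, and $\chi$ is constant on each original colour class of $\HH_0$. It follows that, on $\HH_0$, the colouring $\chi$ is the original one followed by a permutation $\pi$ of $[r]$. We call $\chi$ and $\pi$ \emph{aligned} if $\pi$ fixes each of $1$, $2$ and $3$.

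The words were chosen with the following lemma in mind. Subsequences need not be consecutive.

\begin{lemma}\label{lem:words}
The word $\pi(\sigma_i)$ is a subsequence of $w_j$ if and only if $\pi$ is aligned and $i\neq j$. The word $\pi(\sigma_i1)$ is never a subsequence of $w_j$.
\end{lemma}

\begin{proof}
Both $\sigma_i$ and $w_j$ have $m$ ones and $m$ twos, and they have one and $m-1$ threes, respectively. If $\pi(\sigma_i)$ is a subsequence of $w_j$, then $\pi$ must therefore preserve $\{1,2,3\}$ and fix $3$, and the embedding must use every $1$ in $w_j$. Since $w_j$ begins with $1$, so does $\pi(\sigma_i)$, and $\pi$ is aligned. An embedding must now send each block of $\sigma_i$ into the corresponding block of $w_j$, which is possible exactly when $i\neq j$. Finally, $\sigma_i1$ has too many ones.
\end{proof}

Together with Lemma~\ref{lem:jensen}, the next lemma proves part (i) of Theorem~\ref{thm:transfer}.

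\begin{lemma}\label{lem:yes}
If $\G$ is entropy-Sidorenko, then so are $\HH_0$ and $\HH$.
\end{lemma}

\begin{proof}
Let $X=(X_1,\dots,X_r)$ be given. Suppose that a coloured $r$-graph $\FF$ is built from one edge by repeatedly adding an edge that meets the earlier ones in a single vertex. We may label it by completing each new edge to a copy of $X$, independently of the past given that vertex. This \emph{Markov labelling} has total correlation $e(\FF)D(X)$.

Let $U$ be the Markov labelling of the union of the $m$ paths of $\HH_0$ at one hub. Let $Y_i$ be its restriction to the leaves of the path of type $i$ and let $\delta_i\geq0$ be the total correlation of these leaves. Regard $Y=(Y_1,\dots,Y_m)$ as a vector with $m$ entries and let $Y'=(Y'_v)_{v\in V(\G)}$ be the vector that the hypothesis on $\G$ provides for $Y$. Use $Y'$ to label all the leaves of $\HH_0$. Then, conditionally independently at each hub, complete the labelling to a copy of $U$. If $\G$ has $v_i$ vertices of colour $i$, the result has total correlation
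\[
D(Y')+\sum_iv_i\delta_i+e(\G)\Big(D(U)-D(Y)-\sum_i\delta_i\Big)\leq e(\G)D(U)=e(\HH_0)D(X).
\]
So $\HH_0$ is entropy-Sidorenko.

Now let $e=e(\HH_0)$ and let $v_c$ be the number of vertices of colour $c$ in $\HH_0$. Attach one path from each anchor to a single edge and take the Markov labelling. Denote its restriction to that edge by $X$, to the $c$th path by $P_c$ and to the leaves of that path by $O_c$. Put $O=(O_1,\dots,O_r)$, so that $h(X,O)=h(X)+\sum_ch(O_c\mid X_c)$.

We label the leaves of the anchors of $\HH$ by $O$. Given $O$, we label $\HH_0$ by applying the first part to the conditional law of $X$. For each anchor path with root of colour $c$, the root and leaves then have the law of $(X_c,O_c)$. We complete each such path to a copy of $P_c$, conditionally independently. In the resulting labelling $\widetilde Y$ of $\HH$, every edge has the law of $X$. By~\eqref{eq:ent} and the bound $h(X_c\mid O)\leq h(X_c\mid O_c)$,
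\[
h(\widetilde Y)\geq h(O)+e\,h(X\mid O)-\sum_c(e-v_c)h(X_c\mid O_c)+\sum_cv_c\big(h(P_c)-h(X_c,O_c)\big).
\]
The first two terms add up to
\[
e\,h(X,O)-(e-1)h(O)\geq e\,h(X)+\sum_c\big(e\,h(O_c\mid X_c)-(e-1)h(O_c)\big).
\]
On substituting this, the terms $h(X_c,O_c)$ cancel and leave
\[
h(\widetilde Y)\geq-eD(X)+\sum_c\big(v_ch(P_c)-(v_c-1)h(O_c)\big).
\]
The anchors partition $V(\HH)$, so the entropies of the individual vertices add up to at most $\sum_c\big(v_c(h(P_c)+D(P_c))-(v_c-1)h(O_c)\big)$. Hence $D(\widetilde Y)\leq eD(X)+\sum_cv_cD(P_c)=e(\HH)D(X)$.
\end{proof}

\subsection{Folding by quasirandom extensions}

A \emph{host} is a function $W:\Omega_1\times\dots\times\Omega_r\to\QQ_{\geq0}$, where the $\Omega_c$ are finite and non-empty. It is \emph{regular} if its average over any one coordinate is identically $1$. A \emph{labelling} $x$ of a coloured $r$-graph $\FF$ gives each vertex of colour $c$ an element of $\Omega_c$. Let $\mu_{\FF,W}$ be the measure on labellings with density $\prod_eW(x_e)$ with respect to the uniform probability measure, and let $\Lambda(\FF,W)$ be its total mass.

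For $c\in[r]$, the \emph{$c$-base} of an edge is what remains when its vertex of colour $c$ is removed. For a $c$-base $P$, let $\Gamma(P)$ be the set of vertices which complete $P$ to an edge. The \emph{fold} $\FF^c$ is obtained by collapsing each $\Gamma(P)$ to a single vertex and discarding repeated edges, so that it has one edge for each $c$-base. The fold is \emph{clean} if those sets $\Gamma(P)$ with at least two elements are disjoint for distinct $P$.

For a word $w$, let $\FF^w$ be the result of folding along its letters from left to right. We view a labelling of $\FF^w$ as a labelling of $\FF$ that is constant on identified vertices. The next lemma says that folding can be carried out by the host.

\begin{lemma}\label{lem:fold}
Let $w$ be a word and consider finitely many coloured $r$-graphs $\FF$ for which all folds along $w$ are clean. For every regular host $W$ and every $\eta>0$, there are a regular host $W'$ and maps $\rho:\Omega'_c\to\Omega_c$ such that, for each $\FF$, the image of $\mu_{\FF,W'}$ under $\rho$ is within $\eta$ of $\mu_{\FF^w,W}$ in total variation.
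\end{lemma}

Like the higher-order tournaments used in~\cite{CLV}, the construction puts random values on $(r-1)$-sets. For a finite set $\Theta$, call a sequence of maps $\theta_n:[n]^{r-1}\to\Theta$ \emph{quasirandom} if it has the following property. Whenever the vertices of a fixed coloured $(r-1)$-graph receive independent uniform labels in $[n]$, the values of $\theta_n$ on its edges converge in distribution to independent uniform elements of $\Theta$. By Azuma's inequality, a sequence of uniformly random maps is almost surely quasirandom.

\begin{proof}[Proof of Lemma~\ref{lem:fold}]
It suffices to treat a single letter. Indeed, if $w=cw'$, we first apply induction to $w'$ and the $\FF^c$, and then apply the one-letter case to the resulting host. For ease of notation, suppose that the letter is $r$.

Choose $q$ so that all the numbers $qW(x,z)/|\Omega_r|$ are integers, where $x=(x_1,\dots,x_{r-1})$. By regularity, for each $x$ there is a map $G_x:\ZZ_q\to\Omega_r$ taking each value $z$ exactly $qW(x,z)/|\Omega_r|$ times. Let $\theta_n:[n]^{r-1}\to\ZZ_q$ be quasirandom. For $i<r$, replace the labels $x_i\in\Omega_i$ by triples $(x_i,\alpha_i,\beta_i)\in\Omega_i\times\ZZ_q\times[n]$, let $\rho$ forget the new entries and put
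\[
W_n=|\Omega_r|\cdot\one\big\{z=G_x\big(\alpha_1+\dots+\alpha_{r-1}+\theta_n(\beta_1,\dots,\beta_{r-1})\big)\big\}.
\]
Averaging over $z$ gives $1$ and averaging over any $\alpha_i$ gives $W$, so $W_n$ is regular.

Fix the old labels on $\FF$ and average over the new ones. As $n\to\infty$, the arguments of $G$ at distinct $r$-bases become independent and uniform. The density of the image of $\mu_{\FF,W_n}$ therefore converges to
\[
\prod_P|\Omega_r|^{|\Gamma(P)|-1}\,\one\{\text{all vertices of $\Gamma(P)$ have the same label $z_P$}\}\,W(x_P,z_P).
\]
Since the fold is clean, $\sum_P(|\Gamma(P)|-1)=v(\FF)-v(\FF^r)$. So this is precisely the density of $\mu_{\FF^r,W}$, viewed as a measure on labellings of $\FF$.
\end{proof}

We now work out how $\HH$ folds. Fix any colouring $\chi$ of $\HH$, and say that two edges are \emph{$j$-equivalent} if their $1$-bases have the same image in $(\HH,\chi)^{w_j}$. An edge is \emph{$j$-isolated} if it is $j$-equivalent only to itself.

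\begin{lemma}\label{lem:foldH}
For each $j\in[m]$, all folds of $(\HH,\chi)$ along $w_j$ are clean and the following hold.
\begin{enumerate}[(i)]
\item Every anchor edge of level $3m+1$ is $j$-isolated.
\item If $\chi$ is aligned and $i\neq j$, then, in each bundle of type $i$, edges of equal level are $j$-equivalent.
\item If $\chi$ is not aligned or $i=j$, then the last edge of each path of type $i$ is $j$-isolated.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that we have folded along the first $\ell$ letters of $w_j$, where $\ell\leq3m-1$. For each bundle, let $t\leq\ell$ be the largest integer such that $\chi(u_1)\cdots\chi(u_t)$ is a subsequence of those letters. By Lemma~\ref{lem:words}, $t$ is always smaller than the height of the root. We claim that the identifications made so far are as follows.
\begin{enumerate}[(a)]
\item In each bundle, and for each $l\leq t$, all vertices of height $l$ are identified.
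\item The only other identifications are between inner vertices of one anchor with a common height $l\geq6m+1-\ell$, and then the two paths involved are also identified at all greater heights.
\end{enumerate}
Note that (a), applied in $\HH_0$, may identify the roots of some anchor paths.

The claim is trivial for $\ell=0$, so assume it for some $\ell<3m-1$. Two edges from different bundles, or from different levels of one bundle, still share at most one vertex. Hence, since $r\geq3$, distinct edges with a common base have the same bundle and level, and they share exactly one spine vertex. If it is the lower one, then, by (a) and (b), the level is $t+1$ and $\Gamma(P)$ is the set of all vertices of height $t+1$ in the bundle. If it is the upper one, then the bundle is an anchor, the level $l$ is at least $6m+1-\ell$ and $\Gamma(P)$ is the set of vertices immediately below one vertex of height $l$.

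A set of the first kind is collapsed exactly when the next letter is $\chi(u_{t+1})$. By Lemma~\ref{lem:words}, it then consists of inner vertices rather than hubs. Its height is at most $3m-1$, whereas sets of the second kind have height at least $3m+2$. Sets of the second kind are disjoint from each other since, by (b), each of their vertices has only one vertex immediately above it. So the next fold is clean and the claim persists.

At the end, the anchor vertices of heights $3m$ and $3m+1$ have not been identified with anything, and neither have the hubs. By Lemma~\ref{lem:words}, the inner vertices of a bundle of type $i$ are identified at every height if $\chi$ is aligned and $i\neq j$. Otherwise, its highest inner vertices are not identified with anything. Every base contains a spine vertex and $j$-equivalent edges have the same bundle and level, which gives (i) and (iii). For (ii), it remains to note that a hub has colour $1$, so it is not in the $1$-base of the last edge.
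\end{proof}

\subsection{The counterexample}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}(ii)]
Let $p$ be a large prime, take $Z$, $A_1,\dots,A_m$ and $B$ from Proposition~\ref{prop:partite} and put $K_j=\ker A_j$ and $\beta=|B|/|Z|$. For each $j$, let $g_j:[n]^{r-1}\to K_j$ be the $n$th term of a quasirandom sequence. Apply Lemma~\ref{lem:fold} to the word $w_j$, the constant host $1$ on $[n]^r$ and all colourings of $\HH$. This gives a regular host $W_j$ and maps $\rho_j$ from its label sets to $[n]$.

We define a host $W^*$ whose labels of colour $c$ are tuples $(x^1_c,\dots,x^m_c,s_c)$, where $x^j_c$ is a label for $W_j$ and $s_c\in Z$:
\[
W^*=\prod_{j=1}^mW_j(x^j_1,\dots,x^j_r)\cdot\one_B(s_1)\cdot|Z|\,\one\Big\{s_1+\dots+s_r=\sum_{j=1}^mg_j\big(\rho_j(x^j_2),\dots,\rho_j(x^j_r)\big)\Big\}.
\]
Averaging first over $s_2$ shows that $W^*$ has mean $\beta$.

Fix a colouring $\chi$ of $\HH$. Keeping $p$ fixed, let $\eta\to0$ in Lemma~\ref{lem:fold} and then let $n\to\infty$. By that lemma and quasirandomness, $\Lambda((\HH,\chi),W^*)$ converges to
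\begin{equation}\label{eq:limit}
\Phi_\chi=\EE\bigg[\prod_{\chi(v)=1}\one_B(s_v)\prod_{e\in E(\HH)}|Z|\,\one\Big\{\sum_{v\in e}s_v=\sum_j\gamma_{e,j}\Big\}\bigg].
\end{equation}
Here the $s_v$ are uniform in $Z$, the $\gamma_{e,j}$ are uniform in $K_j$ and all of these are independent, except that $\gamma_{e,j}=\gamma_{f,j}$ when $e$ and $f$ are $j$-equivalent. We claim that $\Phi_\chi\leq1/p$ if $\chi$ is aligned and $\Phi_\chi\leq1$ otherwise. To see this, discard the factors $\one_B$, except for those at the hubs in the aligned case.

If an edge $e$ is $j$-isolated for every $j$, then $\sum_j\gamma_{e,j}$ is uniform in $K_1+\dots+K_m=Z$ and independent of everything else. Its factor in~\eqref{eq:limit} therefore averages to $1$. The other edges of its path can then be removed one by one, working outwards from $e$, since each has an inner vertex whose label appears in no other remaining factor. By Lemma~\ref{lem:foldH}, this disposes of all the anchors. If $\chi$ is not aligned, it disposes of $\HH_0$ as well, so $\Phi_\chi\leq1$.

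Suppose that $\chi$ is aligned, and write $z_f$ for the label at the hub of $f\in E(\G)$. Consider the bundle of a vertex $v$ of $\G$ with colour $i$ and, within it, the path $e_1,\dots,e_k$ to the hub of $f$. Averaging over the inner vertices turns the factors of this path into
\[
|Z|\,\one\Big\{z_f=\xi_v+\sum_{l=1}^k(-1)^{k-l}\sum_j\gamma_{e_l,j}\Big\},
\]
where $\xi_v$ is a signed sum of the labels of the leaves. Let $y_v$ be the image of the right-hand side under $A_i$. The terms with $j=i$ are killed by $A_i$, so, by Lemma~\ref{lem:foldH}(ii), $y_v$ is the same for all paths in the bundle. By Lemma~\ref{lem:foldH}(iii), the variable $\gamma_{e_k,i}$ occurs in no other factor, and averaging over it leaves $p^{d_i}\one\{A_iz_f=y_v\}$.

The $\xi_v$ are independent and uniform in $Z$, so, given all other variables, the $y_v$ are independent and uniform in the images of the corresponding $A_i$. Averaging over them, we find that $v$ contributes $p^{d_i(\deg v-1)}$ if the values $A_iz_f$ with $f\ni v$ agree and $0$ otherwise. Comparing with~\eqref{eq:nu} gives $\Phi_\chi\leq\nu_\G(B)\leq1/p$, as claimed.

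It remains to symmetrise. Let $\widehat W$ be the tensor product of the $r!$ hosts obtained by permuting the coordinates of $W^*$. Its mean is $\beta^{r!}$ and, for suitable $n$ and $\eta$,
\[
\Lambda((\HH,\chi),\widehat W)=\prod_{\tau\in S_r}\Lambda((\HH,\tau\circ\chi),W^*)\leq2/p
\]
for every $\chi$, because some $\tau\circ\chi$ is aligned. Divide $[0,1]$ into $r$ equal parts and divide the $c$th part equally among the labels of colour $c$. Let $W$ be the $r$-graphon that equals $\widehat W$ on tuples with one point in each part, taken in any order, and vanishes elsewhere. Then
\[
t_\HH(W)=r^{-v(\HH)}\sum_\chi\Lambda((\HH,\chi),\widehat W)\leq2/p,\qquad t_{\K_r}(W)=r!\,r^{-r}\beta^{r!}=p^{-o(1)}.
\]
Since $\HH$ does not depend on $p$, inequality~\eqref{eq:sid} fails once $p$ is large.
\end{proof}

We used $r\geq3$ both to fit three colours on a spine and to ensure that a base has at least two vertices. Whether the Sidorenko property is also undecidable for graphs remains open.

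\section{Entropy inequalities from Turing machines}\label{sec:machine}

We now prove Proposition~\ref{prop:machine}. The form $L_M$ will assert that a certain mutual information is at most a constant times the total error in a list of axioms. As long as $M$ keeps running, the axioms force a sequence of mutual informations to grow faster than the errors can accumulate.

\subsection{Rules on the grid}

Let $a$ and $b$ be the translations of $\ZZ^2$ by $(1,0)$ and $(0,1)$. A \emph{rule system} has finitely many \emph{predicates}, two of which are called $S$ and $R$, and finitely many \emph{rules}. Each rule has the form $T'=gT$ with $g\in\{a,b\}$ or the form $T\cap T'\subseteq T''$. A \emph{model} assigns a subset of $\ZZ^2$ to each predicate so that $S=\{(0,0)\}$ and all rules hold.

A \emph{derivation} starts from the fact $(0,0)\in S$ and deduces facts about points $u$ of the non-negative quadrant. A rule of the first kind allows us to pass between $u\in T$ and $gu\in T'$ in either direction. A rule of the second kind gives $u\in T''$ from $u\in T$ and $u\in T'$. The \emph{depth} of a derivation is the length of its longest chain of deductions.

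\begin{lemma}\label{lem:rules}
From $M$, one can compute a rule system with the following properties. If $M$ never halts, then $(t,0)\in R$ has a derivation of depth $O(t+1)$ for every $t\geq0$, with an absolute implied constant. If $M$ halts, then there is a model in which every set is finite.
\end{lemma}

\begin{proof}
We may assume that $M$ has a one-way tape whose cell $0$ is marked, and that it starts there and can only halt there. For each time $t$, up to and including the halting time if there is one, and each $0\leq x\leq t+1$, label $(t,x)$ with the contents of cell $x$, including the state if the head is present. Label $(t,t+2)$ with $\#$. Take a predicate for each label and let $R$ be the set of labelled points. Then $S$ determines the three labels at time $0$, each label implies $R$ and the following hold.
\begin{enumerate}[(a)]
\item If $(t,x)$ has a marked, non-halting label, then the labels at $(t,x)$ and $(t,x+1)$ determine a label at $(t+1,x)$.
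\item If $(t+1,x-1)\in R$, then labels at $(t,x-1)$, $(t,x)$ and $(t,x+1)$ determine a label at $(t+1,x)$, where $\#$ is read as a blank.
\item If $(t+1,x-1)\in R$ and $(t,x)$ has label $\#$, then $(t+1,x)$ is blank and $(t+1,x+1)$ has label $\#$.
\end{enumerate}
Each of these implications has at most four premises, at bounded offsets. After adding predicates for the translates and intersections that occur, each is expressed by boundedly many rules. Together they generate all the labels, and $2t+x$ increases strictly from premises to conclusion in (a)--(c), which gives the depth bound. If $M$ halts, the sets just described are finite.
\end{proof}

\subsection{Transporting random variables}

A function $h$ on the subsets of a finite set of \emph{variables} is \emph{almost entropic} if it is a limit of positive multiples of joint entropy functions. Such functions satisfy Shannon's inequalities. We use the usual notation $h(U\mid V)$ and $I(U;V\mid Y)$, and juxtaposition denotes union.

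We need the Ahlswede--K\"orner lemma (see \cite[Lemma~5]{MMRV} or \cite[Lemma~2]{Kaced}). It is usually stated for many independent copies of a distribution, with a sublinear error. Passing to convergent subsequences gives the version below.

\begin{lemma}\label{lem:AK}
If $h$ is almost entropic and $P$, $Q$ and $Y$ are sets of variables, then $h$ has an almost entropic extension by a variable $w$ such that $h(w\mid PQ)=0$ and $h(U\mid w)=h(U\mid Y)$ for $U\in\{P,Q,PQ\}$. In particular,
\[
h(w)=I(PQ;Y),\qquad h(w\mid P)=I(Q;Y\mid P),\qquad h(w\mid Q)=I(P;Y\mid Q).
\]
\end{lemma}

We will also use the Shannon inequalities
\begin{align}
h(U\mid Y)&\leq h(U\mid P)+h(U\mid Q)+I(P;Q\mid Y),\label{eq:meet}\\
h(U\mid V)&\leq h(U\mid VG)+I(G;UV).\label{eq:drop}
\end{align}
Write $U\preceq V$ for the condition $h(U\mid V)=0$, in which case we say that $V$ \emph{determines} $U$. Every condition below asserts that some conditional entropies, conditional mutual informations or total correlations vanish. It holds \emph{with error $\delta$} if each of these quantities is at most $\delta$.

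Suppose that we are given a finite set of \emph{generators}, one of which is called $1$, and a set of \emph{relations} $g''=g'\cdot g$ which includes $g=g\cdot1$ and $g=1\cdot g$ for all $g$. Throughout, $i$, $j$ and $k$ denote distinct elements of $[3]$. A \emph{frame} consists of variables $x_1,x_2,x_3$ and, for each generator $g$, variables $g_{ij}$ such that
\begin{enumerate}
\item[(F1)] $x_1$, $x_2$ and $x_3$ are independent;
\item[(F2)] $x_i$, $x_j$ and $g_{ij}$ are pairwise independent and any two of them determine the third;
\item[(F3)] for each relation $g''=g'\cdot g$, any two of $g_{ij}$, $g'_{jk}$ and $g''_{ik}$ determine the third.
\end{enumerate}
Frames are versions of the partial Dowling geometries in~\cite{KY,Y}. For triples of variables $V=(V_1,V_2,V_3)$ and $V'$, write $V\xrightarrow{g}V'$ if $V'_j\preceq V_ig_{ij}$ and $V_i\preceq V'_jg_{ij}$ for all $i\neq j$. An \emph{object} is a triple $V$ with $V_i\preceq x_i$ for all $i$ and $V\xrightarrow{1}V$. When an object appears inside $h$, $I$, $D$ or $\preceq$, it stands for its first entry.

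In the example to keep in mind, the generators are permutations of a finite set $\Omega$ satisfying the relations and the objects are subsets of $\Omega$. The variables are the following linear functions of $x_1,x_2,x_3\in\QQ^\Omega$:
\begin{equation}\label{eq:model}
g_{ij}=x_j-x_i\circ g^{-1},\qquad V_i=x_i|_V .
\end{equation}
With rank in place of $h$, these form a frame, $V\xrightarrow{g}gV$ and the rank of a family of objects is the size of their union. The next lemma says that every approximate frame behaves in a similar way.

\begin{lemma}\label{lem:transport}
There is an absolute constant $C$ such that, if the frame conditions and the hypotheses below hold with error $\delta$, then the conclusions hold with error $C\delta$.
\begin{enumerate}[(i)]
\item If $U\xrightarrow{g}U'$, $V\xrightarrow{g}V'$ and $Y\xrightarrow{g}Y'$ are objects, then $|h(UVY)-h(U'V'Y')|\leq C\delta$.
\item Let $V$, $V'$ and $V''$ be objects with $V\xrightarrow{g}V'$ and let $g''=g'\cdot g$ be a relation. Then each of $V'\xrightarrow{g'}V''$ and $V\xrightarrow{g''}V''$ implies the other.
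\item For each object $V$ and generator $g$, some almost entropic extension contains an object $gV$ with $V\xrightarrow{g}gV$.
\end{enumerate}
\end{lemma}

\begin{proof}
All equations, inequalities and relations in this proof are up to $O(\delta)$. By (F1) and (F2), all variables of the frame have the same entropy $d$, and $g_{ij}$ is independent of $x_ix_k$ and of $x_jx_k$.

For (i), note that $g_{12}$ is independent of $x_1$ and of $x_2$, so
\[
h(U_1V_1Y_1)=h(U_1V_1Y_1\mid g_{12})=h(U'_2V'_2Y'_2\mid g_{12})=h(U'_2V'_2Y'_2).
\]
The same argument with the generator $1$ allows us to change the index freely.

For (ii), either hypothesis implies that $V_i$, $V'_j$ and $V''_k$ determine one another given $g_{ij}g'_{jk}g''_{ik}$. By (F3), this triple is equivalent to $g''_{ik}g_{ij}$. Since $V_iV''_kg''_{ik}\preceq x_ix_k$, we may drop $g_{ij}$ by~\eqref{eq:drop}, and so $V\xrightarrow{g''}V''$. The triple is also equivalent to $g'_{jk}g_{ij}$, and dropping $g_{ij}$ in the same way gives $V'\xrightarrow{g'}V''$. The only property of an object used here is that $x_i$ determines its $i$th entry.

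For (iii), let $v=h(V)$, fix $k$ and put $P=V_ig_{ik}$ and $Y=V_jg_{jk}$. As $P\preceq x_ix_k$ and $Y\preceq x_jx_k$, we have $I(P;Y\mid x_k)=0$. Next, $h(P)=v+d$ and $h(P\mid x_k)=d$, so $I(x_k;P)=v$, and likewise $I(x_k;Y)=v$. The relation $g=g\cdot1$ gives $1_{ij}\preceq g_{ik}g_{jk}$, so $PY\preceq V_ig_{ik}g_{jk}$ and $h(PY)\leq v+2d$. Since $h(PY\mid x_k)=2d$, we get $I(x_k;PY)\leq v$. Therefore,
\[
I(x_k;Y\mid P)=I(x_k;P\mid Y)=0 .
\]
Lemma~\ref{lem:AK} with $Q=x_k$ now gives a variable $V'_k$ with $h(V'_k)=v$, $V'_k\preceq P$ and $V'_k\preceq x_k$. By~\eqref{eq:meet}, also $V'_k\preceq Y$. Moreover, $V'_kg_{ik}\preceq P$ and both sides have entropy $v+d$, so $V_i\preceq V'_kg_{ik}$, and similarly $V_j\preceq V'_kg_{jk}$. Doing this for each $k$ gives $V\xrightarrow{g}V'$. Finally, the argument for (ii), with the relation $g=1\cdot g$ and $V''=V'$, shows that $V'\xrightarrow{1}V'$.
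\end{proof}

\subsection{The inequality}

\begin{proof}[Proof of Proposition~\ref{prop:machine}]
Let $J$ be a positive integer, an absolute constant to be fixed later. From now on, $j$ ranges over $[J]$. The generators are $1,a,b,s_1,\dots,s_J$ and a symbol $ag$ for each $g\in\{b,s_1,\dots,s_J\}$. Besides the relations involving $1$, we impose $ag=a\cdot g$ and $ag=g\cdot a$.

The variables of $L_M$ are those of a frame, a triple for each predicate of the system in Lemma~\ref{lem:rules} and further triples $N$, $N'$, $Q$, $P$, $E$, $Q^{(j)}$ and $P^{(j)}$. The \emph{axioms} are (F1)--(F3), the statements that these triples are objects and the following.
\begin{enumerate}
\item[(A1)] $T\xrightarrow{g}T'$ for each rule $T'=gT$, and $I(T;T'\mid T'')=0$ for each rule $T\cap T'\subseteq T''$.
\item[(A2)] $N\xrightarrow{a}N$, \ $N'\xrightarrow{a}N'$, \ $QP\preceq N$, \ $SE\preceq N'$, \ $I(N;N')=0$ \ and \ $I(R;E)=0$.
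\item[(A3)] $Q\xrightarrow{s_j}Q^{(j)}$, \ $P\xrightarrow{as_j}P^{(j)}$, \ $Q^{(j)}\preceq QS$, \ $P^{(j)}\preceq PE$ \ and \ $D(P^{(1)},\dots,P^{(J)})=0$.
\end{enumerate}
Let $\varepsilon$ be the sum of all the non-negative quantities that the axioms require to vanish, and put
\[
L_M=J\varepsilon-I(Q;P).
\]

Suppose first that $M$ halts. Take a model with finite sets and choose $\ell\geq1$ with $(\ell,0)\notin R$. For large $n$, reduction modulo $n$ is injective on the union of these sets and the points $(0,0),\dots,(\ell,0)$, so the rules still hold in $\ZZ_n^2$. Let $\Omega$ consist of the pairs $(u,\omega)$, where $u\in\ZZ_n^2$ and $\omega$ is a word over $[J]$ of length at most $\ell$. Let $a$ and $b$ translate $u$. Let $s_j$ act on $\omega$ by any permutation that sends $\omega$ to $\omega j$ whenever $|\omega|<\ell$.

Let $N$ and $N'$ be the parts of $\Omega$ where $|\omega|<\ell$ and $|\omega|=\ell$, respectively. Interpret each predicate $T$ as $\{(u,\omega)\in N':u\in T\}$ and put
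\[
Q=\{(u,\omega)\in N:u=(0,0)\}.
\]
Let $P$ and $E$ be the sets of points with $u=(|\omega|,0)$ in $N$ and in $N'$, respectively, and let $Q^{(j)}=s_jQ$ and $P^{(j)}=as_jP$. Then $Q^{(j)}\subseteq Q\cup S$, the $P^{(j)}$ are disjoint subsets of $P\cup E$ and $R\cap E=\emptyset$. So the linear maps~\eqref{eq:model} satisfy every axiom exactly. Since $|Q\cap P|=1$, they give $L_M=-1$.

Suppose now that $M$ never halts, and take any joint distribution of the variables. Each axiom holds with error $\varepsilon$. Fix a large integer $\ell$. By Lemma~\ref{lem:transport}(iii), we may pass to an extension containing the finitely many objects $a^tb^xS$, $a^tQ$ and $a^tQ^{(j)}$ needed below, where $a^tU$ is obtained from $U$ by applying $a$ repeatedly.

If $U\xrightarrow{g}V$ with $g\in\{b,s_1,\dots,s_J\}$, then Lemma~\ref{lem:transport}(ii), used with each of the two relations for $ag$, gives $U\xrightarrow{ag}aV$ and then $aU\xrightarrow{g}aV$. By induction,
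\begin{equation}\label{eq:commute}
a^tb^xS\xrightarrow{\ b\ }a^tb^{x+1}S\qquad\text{and}\qquad a^tQ\xrightarrow{as_j}a^{t+1}Q^{(j)},
\end{equation}
with errors $C^{O(t+x+1)}\varepsilon$ and $C^{O(t+1)}\varepsilon$, where we take $C\geq2$.

We can now follow any derivation, reading the fact $(t,x)\in T$ as $a^tb^xS\preceq T$. A step of the first kind is justified by (A1) and Lemma~\ref{lem:transport}(i), and a step of the second kind by (A1) and~\eqref{eq:meet}. A derivation of depth $k$ only involves points with $t+x\leq k$, so its conclusion holds with error $C^{O(k+1)}\varepsilon$. This gives the first of the relations
\begin{equation}\label{eq:facts}
a^tS\preceq R,\qquad a^tQ\preceq N,\qquad a^tS\preceq N',\qquad a^tQ^{(j)}\preceq(a^tQ)(a^tS).
\end{equation}
The other three follow from (A2), (A3) and Lemma~\ref{lem:transport}(i). All four hold with error $C^{O(t+1)}\varepsilon$, and the implied constants depend on neither $M$ nor $J$.

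Put $\beta_t=I(a^tQ;P)$. For $t<\ell$, abbreviate $\bar Q=a^{t+1}Q$ and $\bar S=a^{t+1}S$. By~\eqref{eq:commute}, (A3), Lemma~\ref{lem:transport}(i) and~\eqref{eq:facts}, for each $j$,
\[
\beta_t\leq I(a^{t+1}Q^{(j)};P^{(j)})+C^{O(t+1)}\varepsilon\leq I(\bar Q\bar S;P^{(j)})+C^{O(t+1)}\varepsilon .
\]
By the last two axioms in (A3),
\[
\sum_jI(\bar Q\bar S;P^{(j)})\leq I(\bar Q\bar S;P^{(1)}\cdots P^{(J)})+\varepsilon\leq I(\bar Q\bar S;PE)+(J+1)\varepsilon .
\]
Finally, by subadditivity, (A2) and~\eqref{eq:facts},
\[
I(\bar Q\bar S;PE)\leq I(\bar Q;P)+I(\bar S;E)+I(\bar QP;\bar SE)\leq\beta_{t+1}+C^{O(t+1)}\varepsilon .
\]
Combining the three estimates gives $\beta_t\leq\beta_{t+1}/J+C_1^{t+1}\varepsilon$ for an absolute integer constant $C_1$ that does not depend on $J$. We take $J=2C_1$. Since $\beta_\ell\leq h(P)$, iterating yields
\[
I(Q;P)=\beta_0\leq J^{-\ell}h(P)+\sum_{t<\ell}J^{-t}C_1^{t+1}\varepsilon\leq J^{-\ell}h(P)+J\varepsilon .
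\]
Letting $\ell\to\infty$ shows that $L_M$ is valid. This completes the proof of Proposition~\ref{prop:machine} and hence of Theorem~\ref{thm:main}.
\end{proof}

\end{document}
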